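\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\RCAn}{\mathrm{RCA}_0}
\newcommand{\ACAn}{\mathrm{ACA}_0}
\newcommand{\ATRn}{\mathrm{ATR}_0}
\newcommand{\WKL}{\mathrm{WKL}}
\newcommand{\CA}[1]{\Pi^1_{#1}\text{-}\mathrm{CA}_0}
\newcommand{\IND}{\Sigma^1_1\text{-}\mathrm{IND}}
\newcommand{\FC}{\mathrm{FC}}
\newcommand{\SFC}{\Sigma^1_1\text{-}\mathrm{FC}}
\newcommand{\Ztwo}{\mathrm{Z}_2}
\newcommand{\WO}{\mathrm{WO}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\restr}[2]{#1\!\upharpoonright\!#2}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

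\title{Arithmetical Transfinite Recursion\\With and Without Induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that $\ATRn$, together with the failure of $\Sigma^1_1$-induction, eliminates all set quantifiers beyond the first, and we prove an isomorphism theorem for the countable models of this theory. As a consequence, full comprehension with finitely many colors in place of two has the same $\Pi^1_3$-theorems as $\ATRn$, even together with the perfect set property for all projective sets. Adding $\Sigma^1_1$-induction to this form of comprehension yields all $\Pi^1_4$-theorems of full second-order arithmetic.
\end{abstract}

\section{Introduction}

The system $\ATRn$ of \emph{Arithmetical Transfinite Recursion} lets us iterate any arithmetical definition along any well-order, but it has induction only for sets. In particular, it does not prove $\Sigma^1_1$-induction along $\N$, which we denote by $\IND$. Our reference for this system, and for reverse mathematics in general, is \cite{Simpson}.

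In this paper, we determine what happens when the missing induction fails. For \emph{effective} transfinite recursion along a well-order $X$, the role of induction was settled by Uftring \cite{Uftring}. The strong version of that principle is equivalent to $\Pi^0_2$-induction along $X$ and to a well-ordering principle. The weak version is equivalent to the disjunction of this induction and Weak K\H{o}nig's Lemma ($\WKL$). His reversal for the weak version draws information from the \emph{failure} of an axiom, namely $\WKL$.

In \cite{FKWY}, Fiori-Carones, Ko{\l}odziejczyk, Wong, and Yokoyama drew strong conclusions from the failure of $\Sigma^0_1$-induction. Two countable models of $\WKL_0^*$ with the same numbers and a common counterexample to this induction are isomorphic, and the analytical hierarchy collapses in them. Their theorem has become a tool for conservation proofs (cf.~\cite{Patey}). It concerns a theory that is too weak for primitive recursion. We show that the phenomenon recurs in $\ATRn$, where transfinite recursion takes over the role of compactness. We are not aware of an earlier result of this kind for $\ATRn$. The closest one is due to Simpson \cite{Symmetric}, who built a $\beta$-model in which every definable set is hyperarithmetical and derived conservation results for $\Sigma^1_2$-sentences.

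In Section~\ref{sec:elim}, we prove that $\IND$ fails if and only if every definable class is a union of members of a finite cover by analytic classes. In this case, every formula is equivalent to one built from $\Sigma^1_1$-formulas by connectives and bounded number quantifiers. Moreover, a countable model is then determined up to isomorphism by an initial segment of its numbers and a bounded part of a single hyperjump.

In Section~\ref{sec:FC}, we apply this to \emph{Finite Comprehension} ($\FC$). This scheme says that every formula $\varphi(x)$ has a constant truth value on each class of some finite coloring of $\N$. With two colors, it would be full second-order arithmetic $\Ztwo$. We show that $\FC$ implies $\ATRn$ and is $\Pi^1_3$-conservative over it, whereas $\FC + \IND$ has the same $\Pi^1_4$-theorems as $\Ztwo$. So a single instance of induction separates the strength of $\ATRn$ from that of $\Ztwo$. As in Uftring's theorem, a disjunction appears: $\FC$ for $\Sigma^1_1$-formulas holds if and only if we have $\CA{1}$ or $\ATRn + \lnot\IND$.

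In Section~\ref{sec:reg}, we show that $\ATRn + \lnot\IND$ proves the perfect set property and a form of the Baire property for all definable classes. These schemes can thus be added to the conservation result. For comparison, over $\mathrm{ZFC}$ the perfect set property for projective sets is equiconsistent with an inaccessible cardinal (cf.~\cite{Solovay}).

\section{Elimination of Set Quantifiers}\label{sec:elim}

We begin with some conventions. Formulas may contain parameters unless we say otherwise. $\ATRn$ proves that, of any two well-orders, one is isomorphic to an initial segment of the other. It also proves $\Sigma^1_1$-choice (cf.~\cite[Theorems V.6.8 and V.8.3]{Simpson}). The latter yields $\Delta^1_1$-comprehension and the closure of $\Sigma^1_1$-formulas under number quantifiers. It also provides a choice function whenever $\forall x\,\exists y\ \chi(x,y)$ holds for a $\Sigma^1_1$-formula $\chi$.

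Over $\ATRn$, the principle $\IND$ implies \emph{bounded $\Sigma^1_1$-comprehension}. Indeed, given $\chi$ and $m$, there is a largest $s$ such that some $s$ numbers below $m$ satisfy $\chi$. These are then all the numbers below $m$ that do.

Let $\langle\cdot,\cdot\rangle$ be the Cantor pairing function. We fix a universal $\Sigma^1_1$-formula $\sigma(e,Z)$: every $\Sigma^1_1$-formula $\chi(x,Z)$ without further parameters is provably equivalent to $\sigma(\langle k,x\rangle,Z)$ for some standard $k$, which we call an \emph{index} of $\chi$. The Kleene--Brouwer construction gives an arithmetically defined linear order $K(e,Z)$ that is ill-founded if and only if $\sigma(e,Z)$ holds (cf.~\cite[Section V.1]{Simpson}).

\begin{definition}[Finite analytic cover]
A \emph{finite analytic cover} consists of a set $B$ and numbers $e_0,\dots,e_{m-1}$ such that every set lies in one of the classes
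\[
P_j := \{X \mid \sigma(e_j, B\oplus X)\} \qquad (j<m).
\]
It \emph{decides} a formula $\varphi(X)$ if $\varphi$ has a constant truth value on each $P_j$.
\end{definition}

Here, $m$ is a number in the sense of the theory, so it may be nonstandard in a model. We do not require that those $j$ for which $\varphi$ holds on $P_j$ form a set. Our first main result is the following:

\begin{theorem}[$\ATRn$]\label{thm:cover}
The following are equivalent:
\begin{enumerate}[label=\alph*)]
\item $\IND$ fails,
\item Every formula $\varphi(X)$ is decided by a finite analytic cover,
\item The formula $\WO(X)$, stating that $X$ is a well-order, is decided by a finite analytic cover.
\end{enumerate}
\end{theorem}

Statement b) is a scheme, and c) is one of its instances. We will derive b) from an explicit elimination of quantifiers. First, we turn the failure of induction into a scale for measuring linear orders:

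\begin{definition}[Ladder]
A \emph{ladder} of length $n$ is a sequence $A=(L_i)_{i\le n}$ of linear orders, each an initial segment of the next, such that
\begin{itemize}
\item $L_0$ is a well-order but $L_n$ is not, and
\item if $L_i$ is a well-order for $i<n$, then so is $L_{i+1}$.
\end{itemize}
We write $i\in I$ for the $\Pi^1_1$-formula $i\le n\land\WO(L_i)$ and call $I$ the \emph{cut} of $A$.
\end{definition}

The cut is closed downwards and under successors. In particular, if $i\le n$ lies outside of $I$, then $i>0$ and $i-1\notin I$.

\begin{lemma}[$\ATRn$]\label{lem:ladder}
If $\IND$ fails, then there is a ladder. For any ladder, a $\Sigma^1_1$-formula that holds for all $i\in I$ also holds for some $i\le n$ with $i\notin I$.
\end{lemma}

\begin{proof}
Let $\chi$ be a $\Sigma^1_1$-formula with $\chi(0)$, $\forall i\,(\chi(i)\to\chi(i+1))$, and $\lnot\chi(n)$. Choose linear orders $K_0,\dots,K_n$ with $\WO(K_i)\leftrightarrow\lnot\chi(n-i)$. Then $K_0$ is a well-order, $K_n$ is not, and $\WO(K_i)$ implies $\WO(K_{i+1})$. Since finite sums of well-orders are well-orders, the sums $L_i:=K_0+\dots+K_i$ form a ladder.

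If the second claim failed, then $I$ would have a $\Sigma^1_1$-definition. It would thus be a set by $\Delta^1_1$-comprehension, contradicting induction for sets.
\end{proof}

We refer to the second claim as \emph{overspill}. For the following definitions, fix a ladder $A$ of length $n$.

\begin{definition}[Position]
A number $i\le n$ is a \emph{position} of a linear order $K$ if one of the following holds:
\begin{itemize}
\item $i=n$ and $K$ is ill-founded, or
\item $K$ embeds into $L_i$ and, in case $i>0$, the order $L_{i-1}$ embeds into $K$.
\end{itemize}
\end{definition}

Positions need not be unique. What matters is that being a position is a $\Sigma^1_1$-property that settles whether $K$ is well-founded:

\begin{lemma}[$\ATRn$]\label{lem:position}
Every linear order $K$ has a position. If $i$ is a position of $K$, then $\WO(K)$ is equivalent to $i\in I$.
\end{lemma}

\begin{proof}
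An ill-founded order has position $n$. Assume that $K$ is a well-order. The $\Sigma^1_1$-formula ``$L_i$ embeds into $K$'' implies $i\in I$. By overspill, it must fail for some $j\in I$. Hence, $K$ is isomorphic to an initial segment $S$ of $L_j$. Let $i$ be least with $S\subseteq L_i$. If $i>0$, then $S\not\subseteq L_{i-1}$ yields $L_{i-1}\subseteq S$, as both are initial segments of $L_j$. So $i$ is a position of $K$.

Now, let $i$ be any position of $K$. If $i\in I$, then $i\neq n$, so $K$ embeds into the well-order $L_i$. If $i\notin I$, then either $K$ is ill-founded by the first clause or the ill-founded order $L_{i-1}$ embeds into $K$.
\end{proof}

\begin{definition}[Code]
For $c<(n+1)^b$ and $e<b$, let $c(e)$ be the $e$-th digit of $c$ in base $n+1$. We call $c$ a \emph{$b$-code} of a set $X$ if $c(e)$ is a position of $K(e,A\oplus X)$ for every $e<b$.
\end{definition}

\begin{lemma}[$\ATRn$]\label{lem:code}
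Every set $X$ has a $b$-code, for every $b$. If $c$ is a $b$-code of $X$, then all $e<b$ satisfy
\[
\sigma(e,A\oplus X)\leftrightarrow c(e)\notin I.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:position} and $\Sigma^1_1$-choice, there is a function that picks a position of $K(e,A\oplus X)$ for each $e<b$. Its values are the digits of a $b$-code. The equivalence is the second claim of Lemma~\ref{lem:position}.
\end{proof}

Thus, a code tells us both which of the first $b$ analytic properties hold for $X$ and which fail. Nevertheless, having a given code is a $\Sigma^1_1$-property, and it remains so under an existential set quantifier. We can therefore fix an index $k_0$ such that $\ATRn$ proves
\begin{equation}\label{eq:k0}
\sigma(\langle k_0,\langle d,b\rangle\rangle,A\oplus X)\leftrightarrow\exists Y\,(\text{$d$ is a $b$-code of $X\oplus Y$}).
\end{equation}
Put $\nu(n,b):=\langle k_0,\langle (n+1)^b,b\rangle\rangle$. This number exceeds $b$ as well as $\langle k_0,\langle d,b\rangle\rangle$ for all $d<(n+1)^b$, and it increases with $b$.

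A \emph{cut formula} is built by connectives and bounded number quantifiers from formulas $t\in I$, where terms may contain elementary functions. In particular, it speaks about sets only through the cut.

\begin{theorem}[Elimination of set quantifiers]\label{thm:elim}
For every formula $\varphi(X)$ without further parameters, there are an elementary function $b_\varphi$ and a cut formula $\varphi^*(c,n)$ such that $\ATRn$ proves the following: If $A$ is a ladder of length $n$ and $c$ is a $b_\varphi(n)$-code of $X$, then
\[
\varphi(X)\leftrightarrow\varphi^*(c,n).
\]
\end{theorem}

\begin{proof}
Put $\varphi$ into prenex form. We can replace each number variable in the prefix by a set variable, where a set stands for its least element and the empty set stands for $0$. The matrix is then arithmetical in an iterated join $(\cdots(X\oplus Y_1)\oplus\cdots)\oplus Y_m$. Hence, it suffices to treat arithmetical formulas, negation, and the step from $\varphi(X)$ to $\exists Y\,\varphi(X\oplus Y)$. We argue by induction in the metatheory.

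An arithmetical formula $\varphi(X)$ is equivalent to $\sigma(e,A\oplus X)$ for some standard $e$. By Lemma~\ref{lem:code}, we can take $b_\varphi(n):=e+1$ and let $\varphi^*$ be $c(e)\notin I$. For a negation, we keep $b_\varphi$ and negate $\varphi^*$.

Now, consider $\psi(X):=\exists Y\,\varphi(X\oplus Y)$. Write $b:=b_\varphi(n)$, and define $b_\psi(n):=\nu(n,b)$ as well as
\[
\psi^*(c,n):=\exists d<(n+1)^b\,\big(c(\langle k_0,\langle d,b\rangle\rangle)\notin I\land\varphi^*(d,n)\big).
\]
Let $c$ be a $b_\psi(n)$-code of $X$. By Lemma~\ref{lem:code} and (\ref{eq:k0}), the first conjunct holds if and only if $d$ is a $b$-code of $X\oplus Y$ for some $Y$.

If $Y$ witnesses $\psi(X)$, let $d$ be a $b$-code of $X\oplus Y$. The induction hypothesis gives $\varphi^*(d,n)$, so $d$ witnesses $\psi^*(c,n)$. Conversely, if $d$ witnesses $\psi^*(c,n)$, then it is a $b$-code of some $X\oplus Y$. The induction hypothesis gives $\varphi(X\oplus Y)$.
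\end{proof}

With $b:=b_\varphi(n)$, the formula $\varphi(X)$ is thus equivalent to
\[
\exists c<(n+1)^b\,\big(\text{$c$ is a $b$-code of $X$}\land\varphi^*(c,n)\big).
\]
This is built from $\Sigma^1_1$-formulas by connectives and bounded number quantifiers. Further parameters can always be joined to $X$, with numbers represented by singletons.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Assume a), and let $A$ be a ladder. Given $\varphi(X)$, let $B$ be the join of its parameters. We view $\varphi$ as a formula about $B\oplus X$ and put $b:=b_\varphi(n)$. The classes
\[
\{X\mid\text{$c$ is a $b$-code of $B\oplus X$}\}\qquad (c<(n+1)^b)
\]
are uniformly $\Sigma^1_1$ in $A\oplus B$. They form a cover by Lemma~\ref{lem:code}, and they decide $\varphi$ by Theorem~\ref{thm:elim}. This proves b), which includes c).

Finally, assume both c) and $\IND$. By bounded $\Sigma^1_1$-comprehension, we can form the set $F$ of all $j<m$ such that $P_j$ has a member that is not a well-order. Then $\WO(X)$ is equivalent to the $\Sigma^1_1$-formula $\exists j<m\,(j\notin F\land X\in P_j)$. This is refutable in $\ACAn$ (cf.~\cite[Theorem V.1.9]{Simpson}).
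\end{proof}

We continue with two consequences for models. The first says that new sets cannot change the truth of any statement unless they change the cut:

\begin{corollary}
Let $\cM\subseteq\cN$ be models of $\ATRn$ with the same numbers. If some ladder of $\cM$ has the same cut in $\cM$ and $\cN$, then $\cM$ is an elementary submodel of $\cN$.
\end{corollary}

\begin{proof}
The given ladder is also a ladder in $\cN$. A code of $X$ in $\cM$ remains one in $\cN$, since this is a $\Sigma^1_1$-property. Cut formulas have the same truth value in both models. So the claim follows from Theorem~\ref{thm:elim}.
\end{proof}

For the second, consider models $\cM$ and $\cN$ of $\ATRn$ whose numbers share an initial segment $S$ that is closed under addition, multiplication, and exponentiation. Let $A\in\cM$ and $B\in\cN$ be ladders of the same length $n\in S$. We say that $X\in\cM$ and $Y\in\cN$ \emph{agree below} $b\in S$ if all $e<b$ satisfy
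\[
\cM\models\sigma(e,A\oplus X)\quad\Longleftrightarrow\quad\cN\models\sigma(e,B\oplus Y).
\]
Let $J$ consist of the numbers that are bounded by a standard number of exponentiations applied to $n$.

\begin{theorem}[Isomorphism theorem]\label{thm:iso}
Assume that $\cM$ and $\cN$ are countable and that $X$ and $Y$ agree below some $b\in S\setminus J$. Then there is an isomorphism from $\cM$ onto $\cN$ that maps $A$ to $B$, maps $X$ to $Y$, and fixes $J$ pointwise.
\end{theorem}

The proof is a back-and-forth construction with a shrinking bound, an idea that we take from \cite[Theorem 2.1]{FKWY}.

\begin{proof}
Call two sets \emph{matching} if they agree below some number in $S\setminus J$. Matching sets, together with their ladders, satisfy the same $\Sigma^1_1$-formulas with parameters from $J$. In particular, $A$ and $B$ have the same cut $I$.

Let $X$ and $Y$ agree below $b\in S\setminus J$, and let $X'\in\cM$ be arbitrary. We claim that $X\oplus X'$ matches $Y\oplus Y'$ for some $Y'\in\cN$. Let $b'$ be maximal with $\nu(n,b')\le b$. Since $J$ is closed under elementary functions, we have $b'\notin J$. In $\cM$, choose a $b'$-code $d$ of $X\oplus X'$. By (\ref{eq:k0}), we get
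\[
\cM\models\sigma(\langle k_0,\langle d,b'\rangle\rangle,A\oplus X).
\]
The first argument is smaller than $b$, so the same holds in $\cN$ for $B\oplus Y$. Hence, $\cN$ contains a set $Y'$ such that $d$ is a $b'$-code of $Y\oplus Y'$. Both models compute the same digits of $d$ and have the same cut. By Lemma~\ref{lem:code}, the sets $X\oplus X'$ and $Y\oplus Y'$ agree below $b'$.

We alternate between this claim and its symmetric version. This yields enumerations $X=X_0,X_1,\dots$ and $Y=Y_0,Y_1,\dots$ of all sets of the two models such that corresponding iterated joins match. Thus, $X_m\mapsto Y_m$ preserves all arithmetical formulas with the ladder and with numbers from $J$ as parameters. It is therefore a well-defined bijection that maps $A$ to $B$. It maps singletons onto singletons, which induces a bijection between the numbers. The latter fixes $J$ and respects arithmetic and membership.
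\end{proof}

The length of a ladder is nonstandard, so every model has numbers above $J$. Hence, two countable models of $\ATRn$ with the same numbers are isomorphic as soon as they share a ladder and agree on its hyperjump.

\section{Finite Comprehension}\label{sec:FC}

Comprehension for $\varphi(x)$ amounts to a coloring of $\N$ with two colors such that the truth value of $\varphi(x)$ depends only on the color of $x$. In this section, we allow any finite number of colors. Although Section~\ref{sec:elim} has content only for nonstandard models, it will determine exactly how strong this principle is.

\begin{definition}[Finite Comprehension]
The scheme $\FC$ of \emph{Finite Comprehension} consists of the universal closures of
\[
\exists k\ \exists g\colon\N\to k\ \ \forall x,y\ \big(g(x)=g(y)\to(\varphi(x)\leftrightarrow\varphi(y))\big)
\]
for all formulas $\varphi$ in which $k$ and $g$ are not free. We say that such a $g$ \emph{decides} $\varphi$. The restriction to $\Sigma^1_1$-formulas is denoted by $\SFC$.
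\end{definition}

The main results of this section are the following two theorems:

\begin{theorem}[$\RCAn$]\label{thm:disjunction}
The following are equivalent:
\begin{enumerate}[label=\alph*)]
\item $\SFC$,
\item The disjunction of $\CA{1}$ and $\ATRn+\lnot\IND$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:strength}
The theory $\RCAn+\FC$ has the same $\Pi^1_3$-theorems as $\ATRn$. The theory $\RCAn+\FC+\IND$ has the same $\Pi^1_4$-theorems as $\Ztwo$.
\end{theorem}

The proofs consist of four propositions. The first is where we use the elimination of quantifiers:

\begin{proposition}[$\ATRn$]\label{prop:FC}
If $\IND$ fails, then every instance of $\FC$ holds.
\end{proposition}

\begin{proof}
Given $\varphi(x)$, Theorem~\ref{thm:cover} provides a finite analytic cover $(P_j)_{j<m}$ that decides the formula $\exists x\,(X=\{x\}\land\varphi(x))$. By $\Sigma^1_1$-choice, there is a function $g\colon\N\to m$ with $\{x\}\in P_{g(x)}$ for all $x$. This function decides $\varphi$.
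\end{proof}

Conversely, finitely many colors are enough for transfinite recursion. A related derivation of transfinite recursion from a principle of numerical choice was given by Sanders and Taranovsky \cite{ST}.

\begin{proposition}[$\RCAn$]\label{prop:ATR}
$\SFC$ implies $\ATRn$.
\end{proposition}

\begin{proof}
Suppose that $g\colon\N\to k$ decides a $\Sigma^0_1$-formula $\varphi$. By bounded $\Sigma^0_1$-comprehension, the colors of the solutions of $\varphi$ form a set $F$. The solutions are then the numbers $x$ with $g(x)\in F$. So we have $\ACAn$.

Let $X$ be a well-order and $\chi(m,x,Z)$ an arithmetical formula. As in \cite{Uftring}, let $Y^x$ consist of the pairs $(y,m)\in Y$ with $y<_Xx$, and let $H(X,Y)$ express
\[
Y=\{(x,m)\mid x\in X\land\chi(m,x,Y^x)\}.
\]
We write $\restr{X}{x}$ for the initial segment below $x$. In $\ACAn$, there is at most one $Z$ with $H(\restr{X}{x},Z)$ (cf.~\cite[Lemma V.2.3]{Simpson}). Let $g\colon\N\to k$ decide the $\Sigma^1_1$-formula
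\[
\varphi((x,m)):=x\in X\land\exists Z\,\big(H(\restr{X}{x},Z)\land\chi(m,x,Z)\big).
\]

Assume $H(\restr{X}{x},Z)$. By uniqueness, $Z$ consists of the pairs $(y,m)$ with $y<_Xx$ that satisfy $\varphi$. Since $g$ decides $\varphi$, the set $F\subseteq k$ of colors that occur in $Z$ satisfies
\[
Z=\{(y,m)\mid y<_Xx\land g((y,m))\in F\}.
\]
We can therefore replace the quantifier over $Z$ in $\varphi$ by a quantifier over finite sets $F\subseteq k$. So $\varphi$ is equivalent to an arithmetical formula, and its solutions form a set $Y$.

If $H(\restr{X}{y},Y^y)$ holds, then uniqueness yields $(y,m)\in Y\leftrightarrow\chi(m,y,Y^y)$ for all $m$. If this equivalence holds for all $y<_Xx$, then we have $H(\restr{X}{x},Y^x)$. By arithmetical induction along $X$, the equivalence holds for all $y\in X$. This means $H(X,Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disjunction}]
Assume a). By Proposition~\ref{prop:ATR}, we have $\ATRn$. Suppose that $\IND$ holds, and let $g$ decide a $\Sigma^1_1$-formula $\varphi$. By bounded $\Sigma^1_1$-comprehension, the colors of the solutions of $\varphi$ form a set. Hence, so do the solutions, and we get $\CA{1}$.

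Conversely, $\CA{1}$ gives a) with two colors, and $\ATRn+\lnot\IND$ gives a) by Proposition~\ref{prop:FC}.
\end{proof}

Next, we need that assuming the failure of induction is harmless. This is essentially known: it follows from L\"ob's theorem and the connection between induction and uniform reflection (cf.~\cite{Frittaion}). We include a direct argument.

\begin{proposition}\label{prop:cons}
$\ATRn+\lnot\IND$ is $\Pi^1_3$-conservative over $\ATRn$.
\end{proposition}

\begin{proof}
Let $\pi$ be a $\Pi^1_3$-sentence that is not provable in $\ATRn$. Since $\ATRn$ is axiomatized over $\ACAn$ by a $\Pi^1_2$-sentence, the consistent theory $T:=\ATRn+\lnot\pi$ can be written as
\[
\ACAn+\exists B\,\forall X\,\exists Y\ \eta(B,X,Y)
\]
with $\eta$ arithmetical. We show that $T+\IND$ proves the consistency of $T$. By G\"odel's second incompleteness theorem, $T+\lnot\IND$ is then consistent, as required.

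Work in $T+\IND$ and fix a witness $B$. A \emph{chain} of length $k$ over $B$ is a sequence $\mathcal Z_0\subseteq\dots\subseteq\mathcal Z_k$ of countable coded families of sets such that
\begin{itemize}
\item each $\mathcal Z_i$ contains $B$ and is closed under joins, Turing reducibility, and jumps, and
\item for $i<k$ and $X\in\mathcal Z_i$, there is a $Y\in\mathcal Z_{i+1}$ with $\eta(B,X,Y)$.
\end{itemize}
This is an arithmetical property. In $\ATRn$, every set lies in a countable coded $\omega$-model of $\ACAn$ (cf.~\cite[Theorem VIII.1.13]{Simpson}). Together with $\Sigma^1_1$-choice, this shows that there is a chain of length $0$ and that every chain can be extended. By $\IND$, there are chains of all lengths, and each of them lies in an $\omega$-model of $\ACAn$.

By the compactness theorem (cf.~\cite[Theorem IV.3.3]{Simpson}), there is a countable model of $\ACAn$ with a chain, over one of its sets, whose length exceeds every numeral. Keep the numbers of this model, and keep only those sets that occur in $\mathcal Z_k$ for some numeral $k$. The resulting structure satisfies $T$. Its satisfaction relation exists by arithmetical recursion along $\omega$. So $T$ is consistent.
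\end{proof}

It remains to see what induction adds to $\FC$. For this, we use the theory of constructible sets in $\CA{1}$ (cf.~\cite[Section VII.4]{Simpson}). Let $\cM\models\CA{1}$ and $X\in\cM$. For a well-order $W\in\cM$, let $C_W$ be the family of sets of numbers at level $W$ of the constructible hierarchy over $X$. Let $\cM'$ be the submodel of $\cM$ that has the same numbers and whose sets are those in some $C_W$. It is definable in $\cM$ and contains $X$. We need the following standard facts:
\begin{enumerate}[label=(L\arabic*)]
\item Each $C_W$ is enumerated by a set, and $Y\in C_W$ is a $\Sigma^1_1$-property for well-orders $W$. If $W$ embeds into $W'$, then $C_W\subseteq C_{W'}$. Every set of numbers that is definable over the structure $(\N,C_W)$ lies in $\cM'$.
\item $\Sigma^1_2$-formulas are absolute between $\cM'$ and $\cM$. Moreover, $\cM'$ satisfies $\CA{1}$ and the statement that every set lies in some $C_W$.
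\item In $\cM'$, there is a definable linear order $<_L$ of all sets such that, for each $Z$, the sets up to $Z$ can be enumerated increasingly along a well-order.
\end{enumerate}

\begin{proposition}\label{prop:L}
If $\cM\models\RCAn+\FC+\IND$, then $\cM'\models\Ztwo$ for every $X\in\cM$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:disjunction}, we have $\cM\models\CA{1}$, so the facts above apply. We show $\cM'\models\CA{k}$ by induction on $k\ge1$. The base case is part of (L2). For the step, consider $\varphi(x):=\exists Y\,\psi(x,Y)$ for a $\Pi^1_k$-formula $\psi$ with parameters from $\cM'$. Throughout, we evaluate $\varphi$ and $\psi$ in $\cM'$.

For each $x$ with $\varphi(x)$, let $Y_x\oplus W_x$ be the $<_L$-least set in $\cM'$ such that $\psi(x,Y_x)$ holds, $W_x$ is a well-order, and $Y_x\in C_{W_x}$. Such sets exist by (L2). There is a least one by (L3) and $\Pi^1_k$-comprehension in $\cM'$.

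In $\cM$, let $g\colon\N\to l$ decide the property of $\langle x,m\rangle$ that $\varphi(x)$ and $m\in W_x$ hold. Then each $W_x$ is one of the sets
\[
V_{x,F}:=\{m\mid g(\langle x,m\rangle)\in F\}\qquad(x\in\N,\ F\subseteq l),
\]
namely for $F=\{g(\langle x,m\rangle)\mid m\in W_x\}$. Using $\Pi^1_1$-comprehension in $\cM$, we form the sum $W$ of all those $V_{x,F}$ that are well-orders. Then $W$ is a well-order into which every $W_x$ embeds. Hence, $C_W$ contains a witness for every $x$ with $\varphi(x)$. We distinguish two cases:
\begin{itemize}
\item $C_W$ contains all sets of $\cM'$. Then $\{x\mid\varphi(x)\}$ is definable over $(\N,C_W)$, so it lies in $\cM'$ by (L1).
\item Some set of $\cM'$ is not in $C_W$. By (L2), it lies in $C_{W'}$ for a well-order $W'\in\cM'$. Now $W'$ cannot embed into $W$, so $W$ embeds into $W'$ and we have $C_W\subseteq C_{W'}$. Let $(Z_j)_{j\in\N}\in\cM'$ enumerate $C_{W'}$. Then $\varphi(x)$ is equivalent to $\exists j\,\psi(x,Z_j)$. So $\{x\mid\varphi(x)\}$ lies in $\cM'$ by the induction hypothesis and arithmetical comprehension.\qedhere
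\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strength}]
By Propositions~\ref{prop:FC} and~\ref{prop:ATR}, the theory $\RCAn+\FC$ lies between $\ATRn$ and $\ATRn+\lnot\IND$. So the first claim follows from Proposition~\ref{prop:cons}.

For the second claim, note that $\Ztwo$ proves $\FC$ and $\IND$. Conversely, assume that $\Ztwo$ proves $\forall X\,\exists Y\,\chi(X,Y)$ for a $\Pi^1_2$-formula $\chi$. Consider $\cM\models\RCAn+\FC+\IND$ and $X\in\cM$. By Proposition~\ref{prop:L}, there is a $Y\in\cM'$ with $\cM'\models\chi(X,Y)$. By (L2), we get $\cM\models\chi(X,Y)$.
\end{proof}

\begin{remark}
The first claim of Theorem~\ref{thm:strength} does not extend to $\Sigma^1_3$-sentences. The instance of $\FC$ for $\sigma(x,\emptyset)$ has this complexity. A $\beta$-model that satisfies it contains the hyperjump of the empty set. However, there are $\beta$-models without this hyperjump, and they satisfy $\ATRn$ (cf.~\cite[Section VII.2]{Simpson}).
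\end{remark}

\section{Regularity of Definable Classes}\label{sec:reg}

In this section, we transfer two classical properties of analytic classes to all definable ones. We identify sets with infinite $0$-$1$-sequences, and write $X[k]$ for the initial segment of length $k$ and $\sqsubseteq$ for the initial segment relation. A set $O$ of finite $0$-$1$-sequences is \emph{dense} if every such sequence has an extension in $O$. We say that $X$ \emph{meets} $O$ if some $X[k]$ lies in $O$. A class is \emph{meager} if there is a sequence of dense sets such that no member of the class meets all of them.

\begin{theorem}[$\ATRn$]\label{thm:reg}
Assume that $\IND$ fails. Then the following hold for all formulas $\varphi(X)$ and $\psi(X,Y)$:
\begin{enumerate}[label=\alph*)]
\item Either some sequence of sets contains every $X$ with $\varphi(X)$, or there is a perfect tree all of whose paths satisfy $\varphi$.
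\item Either the class $\{X\mid\exists Y\,\psi(X,Y)\}$ is meager, or there are a finite $0$-$1$-sequence $s$, a sequence of dense sets, and a continuous function $F$ such that $\psi(X,F(X))$ holds for every $X\sqsupseteq s$ that meets all these sets.
\end{enumerate}
\end{theorem}

In particular, every definable class is meager or comeager in some basic open set. For a single analytic class, the arguments below are the classical ones that analyze a tree projecting onto it (cf.~\cite[Section 21]{Kechris}). The additional difficulty is that the relevant members of a cover need not form a set. We therefore analyze all members at once, with a pseudohierarchy (cf.~\cite[Section V.4]{Simpson}) along a ladder:

\begin{lemma}[$\ATRn$]\label{lem:derivative}
Consider a ladder $(L_i)_{i\le n}$, a set $Q$, and a monotone arithmetical operator $\Gamma$ on the subsets of $Q$. There are $j\le n$ with $j\notin I$ and a family $(D_\beta)_{\beta\in L_j}$ with
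\[
D_\beta=\{x\in Q\mid x\in\Gamma(D_\gamma)\text{ for all }\gamma<\beta\}
\]
such that every set $S\subseteq Q$ satisfies one of the following:
\begin{enumerate}[label=(\roman*)]
\item $S$ intersects some set $U\subseteq Q$ with $U\subseteq\Gamma(U)$,
\item $S\cap D_\beta=\emptyset$ for some $i\in I$ and $\beta\in L_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The existence of such a family along $L_i$ is a $\Sigma^1_1$-statement. It holds for $i\in I$ by arithmetical transfinite recursion, so it holds for some $j\notin I$ by overspill.

Assume that (ii) fails for $S$. By overspill, there is an $i\le j$ with $i\notin I$ such that $S$ intersects $D_\beta$ for all $\beta\in L_i$. Choose a descending sequence $\beta_0>\beta_1>\dots$ in $L_i$, and let $U$ be the union of the sets $D_{\beta_k}$. Then $S$ intersects $U$, and we have $D_{\beta_k}\subseteq\Gamma(D_{\beta_{k+1}})\subseteq\Gamma(U)$ for every $k$.
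\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Fix a ladder. For a), let $(P_c)_{c<m}$ be a finite analytic cover that decides $\varphi$. By the normal form theorem, there are nonempty trees $T_c$ of pairs of finite sequences with
\[
X\in P_c\leftrightarrow\exists f\,\forall k\ (X[k],f[k])\in T_c.
\]
Let $Q$ consist of the triples $(c,s,t)$ with $(s,t)\in T_c$. Such a triple lies in $\Gamma(U)$ if $U$ contains two extensions $(c,s_0,t_0)$ and $(c,s_1,t_1)$ of it such that $s_0$ and $s_1$ are incompatible. We apply Lemma~\ref{lem:derivative} to the sets $S_c:=\{(c,\langle\rangle,\langle\rangle)\}$.

If (i) holds for $S_c$, we start at the root and repeatedly choose two such extensions in $U$. Their middle components generate a perfect tree. Every path $X$ through it comes with an $f$ from the last components, so it lies in $P_c$.

If (ii) holds for $S_c$, with witness $i\in I$, consider any $X\in P_c$ with witness $f$. Let $\beta\in L_i$ be least such that some triple $x=(c,X[k],f[k])$ is not in $D_\beta$. Then $x\notin\Gamma(D_\gamma)$ holds for some $\gamma<\beta$. By minimality, all triples $(c,X[l],f[l])$ lie in $D_\gamma$. Hence, every extension $(c,s,t)\in D_\gamma$ of $x$ satisfies $s\sqsubseteq X$, and $X$ is equal to
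\[
X_{x,\gamma}:=\{l\mid s(l)=1\text{ for some extension }(c,s,t)\in D_\gamma\text{ of }x\}.
\]

The sets $X_{x,\gamma}$ for all $x\in Q$ and $\gamma\in L_j$ form a single sequence. Suppose that no perfect tree consists of solutions of $\varphi$. Then (ii) holds for every $c$ such that $P_c$ contains a solution. So our sequence contains all solutions.

For b), let $(P_c)_{c<m}$ decide $\psi$, viewed as a formula about $X\oplus Y$. Choose nonempty trees $T_c$ such that $X\oplus Y\in P_c$ holds if and only if there is a path $(X,f)$ through $T_c$ with $Y=\{k\mid f(k)\text{ is odd}\}$. Now, let $Q$ consist of the triples $(c,s,t)$ with $|s|\ge|t|$ and $(s[|t|],t)\in T_c$. Put
\[
\Gamma(U):=\{(c,s,t)\in Q\mid\forall s'\sqsupseteq s\ \exists s''\sqsupseteq s'\ \exists l\ (c,s'',t*\langle l\rangle)\in U\}.
\]
We apply Lemma~\ref{lem:derivative} to the sets $S_c$ of all triples $(c,s,\langle\rangle)$. Note that each $D_\beta$ is closed under extending the middle component.

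Assume that (i) holds for $S_c$, say with $(c,s,\langle\rangle)\in U\subseteq\Gamma(U)$. For each $(c,s',t)\in U$, consider the sequences that are incompatible with $s'$ or extend some $s''\sqsupseteq s'$ with $(c,s'',t*\langle l\rangle)\in U$ for some $l$. They form a dense set.

Let $X\sqsupseteq s$ meet all these sets. Starting from $(s_0,t_0):=(s,\langle\rangle)$, we can recursively choose triples $(c,s_{k+1},t_{k+1})\in U$ such that $s_k\sqsubseteq s_{k+1}\sqsubseteq X$ holds and $t_{k+1}$ extends $t_k$ by one entry. We always take the triple with the least code. Then $f:=\bigcup_kt_k$ depends continuously on $X$, and $(X,f)$ is a path through $T_c$. So $F(X):=\{k\mid f(k)\text{ is odd}\}$ satisfies $X\oplus F(X)\in P_c$.

To handle (ii), consider $c<m$, a finite sequence $t$, and $\beta\in L_j$. Let $E_{c,t,\beta}$ consist of all $s$ with $|s|\ge|t|$ that satisfy one of the following:
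\begin{itemize}
\item $(c,s,t)\notin Q$ or $(c,s,t)\in D_\beta$,
\item for some $\gamma<\beta$, there are no $s''\sqsupseteq s$ and $l$ with $(c,s'',t*\langle l\rangle)\in D_\gamma$.
\end{itemize}
These sets are dense by the definitions of $\Gamma$ and $D_\beta$. Assume that $X$ meets all of them and that $(X,f)$ is a path through $T_c$. For $i\in I$, we show by induction on $\beta\in L_i$ that every $k$ admits an $s\sqsubseteq X$ with $(c,s,f[k])\in D_\beta$.

Take $s\sqsubseteq X$ in $E_{c,f[k],\beta}$. The triple $(c,s,f[k])$ lies in $Q$. For each $\gamma<\beta$, the induction hypothesis gives an $s''\sqsubseteq X$ with $(c,s'',f[k+1])\in D_\gamma$, and we may assume $s''\sqsupseteq s$. So the second clause fails, and the triple lies in $D_\beta$. For $k=0$, this shows that (ii) fails for $S_c$.

Thus, if the class in b) is not meager, then some $X$ in it meets all sets $E_{c,t,\beta}$. Choose $Y$ with $\psi(X,Y)$ and $c$ with $X\oplus Y\in P_c$. Then $\psi$ holds throughout $P_c$, and (i) holds for $S_c$. The function $F$ from above is as required.
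\end{proof}

Together with Propositions~\ref{prop:FC} and~\ref{prop:cons}, we obtain:

\begin{corollary}
The extension of $\ATRn$ by $\FC$ and by all instances of statements a) and b) from Theorem~\ref{thm:reg} is $\Pi^1_3$-conservative over $\ATRn$.
\end{corollary}

We conclude with a remark on well-ordering principles and two open questions. Freund \cite{Freund} showed that $\Pi^1_1$-induction along $\N$, and hence $\IND$, is equivalent over $\ACAn$ to the statement that every normal function has a fixed point, where normal functions are represented by dilators. So, over $\ATRn$, a single normal function without a fixed point is enough for all the consequences above.

First, we do not know whether $\FC+\IND$ proves all of $\Ztwo$ rather than only its $\Pi^1_4$-theorems. Secondly, the results of \cite{Uftring} treat induction along each well-order separately. Our codes are bounded because a ladder has finite length, so the proof says nothing about models in which $\Pi^1_1$-induction holds along $\N$ but fails along a longer well-order. It remains open whether any form of Theorem~\ref{thm:elim} holds there.

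\end{document}
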